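\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\eps{\epsilon}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\CP{{\mathbb C\mathbb P}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[The unfolding problem in several variables]{The unfolding problem for integrable linear differential systems in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
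\keywords{Confluence, unfolding, irregular singularity, integrable system, $p$-curvature, spectral surface, limit mixed Hodge structure}

\begin{abstract}
In this paper, we determine the range in which irregular singularities come from the confluence of regular ones. All integrable linear systems of size $n$ in $d$ variables, with algebraic coefficients, are limits of regular singular systems of bounded degree if and only if $d=1$ or $n\le2$. The limit is taken on an arbitrarily small open set, and new poles, gauge transformations and ramified covers are allowed. The obstruction is a reciprocity law on the spectral surface, obtained from reduction modulo $p$ and Hodge theory. It applies to an explicit irreducible system of size three which contains the heat equation. For this system the obstruction is additive and exact: the sum of $a$ copies of the system, $b$ copies of its mirror image and any system admitting an unfolding admits an unfolding if and only if $a=b$.
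\end{abstract}
\maketitle

\section{Introduction}

A linear differential system with regular singularities is governed by its monodromy. At an irregular singular point,
$$y'=\frac{A(x)}{x^{k+1}}\cdot y,\qquad k>0,$$
one needs Stokes matrices as well. The classical explanation is that such a point is a collision of regular singular points: replacing $x^{k+1}$ by $x^{k+1}-\eps$ \emph{unfolds} it into $k+1$ simple poles. Ramis \cite{Ra}, Sch\"afke \cite{Sc} and Glutsyuk \cite{G} related the Stokes matrices to the monodromy of the unfolded system. Hurtubise, Lambert and Rousseau \cite{HLR} found complete invariants for generic unfoldings of nonresonant singularities, and Hurtubise and Rousseau \cite{HR} identified their moduli space.

This program starts from the existence of an unfolding, which is immediate in one variable. In several variables the system
\begin{equation}\label{system}
dy=\Omega\cdot y,\qquad \Omega=\sum_{i=1}^dA_i(x)\,dx_i,\qquad d\Omega=\Omega\wedge\Omega,
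\end{equation}
must remain integrable, and one can no longer perturb a denominator at will. Unfoldings are known for important classes. Kimura and Takano \cite{KT} treat the general hypergeometric systems, and Oshima \cite{Os} treats the equations of Knizhnik--Zamolodchikov type attached to rigid systems. Inaba \cite{In} lifts the irregular isomonodromy distribution locally to an unfolded moduli space, without obtaining integrability of the lift. In the other direction, Andr\'e \cite{An} showed that confluence does not occur in families which are integrable with respect to $\eps$ too. Here integrability is required only for each fixed $\eps$.

The present paper addresses the \emph{unfolding problem}: is every system \eqref{system} a limit of integrable systems of the same size with regular singularities? We ask only for convergence on some open set, and for a bound on the degrees of the coefficients. These may be algebraic functions, with poles and branch loci anywhere. We call such a limit \emph{confluent}. The answer (Theorem~\ref{thm:range}) is that \emph{all systems of size $n$ in $d$ variables are confluent if and only if $d=1$ or $n\le2$.}

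The first case of failure is the system $M_s$ given by
\begin{equation}\label{Ms}
\begin{pmatrix}1-t&0&0\\0&-1-t&0\\0&0&-t\end{pmatrix}\frac{\partial y}{\partial x}
=\begin{pmatrix}x&1&0\\0&x&1\\s&0&x+1\end{pmatrix}y,\qquad
\frac{\partial y}{\partial t}=\frac12\frac{\partial^2y}{\partial x^2},
\end{equation}
where $s$ is any transcendental number. For fixed $t\ne0,\pm1$, the first equation has a nonresonant singularity of Poincar\'e rank $2$ at $x=\infty$, of the kind studied in \cite{HLR,HR}. So it has many unfoldings, but no algebraic one is compatible with the deformation in $t$.

We prove a more precise statement. Let $\check M_s$ be the image of $M_s$ under $x\mapsto-x$, and let $N$ be any confluent system. Then \emph{$M_s^{\oplus a}\oplus\check M_s^{\oplus b}\oplus N$ is confluent if and only if $a=b$} (Theorem~\ref{thm:main}). Thus adding confluent systems never removes the obstruction, and confluence does not pass to direct summands.

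The unfoldings are constructed in Section~\ref{sec:positive}. The obstruction is obtained in two steps. The first step is arithmetic (Section~\ref{sec:modp}). Modulo $p$, the eigenvalues of the $p$-curvature are algebraic $1$-forms $\lambda_1,\dots,\lambda_n$; their graphs form the $p$-support studied by Kontsevich \cite{Ko}. They are logarithmic for a regular system, and they vary continuously under confluence. For $M_s$ they depend on $s$ through the $p$-th root of a separable polynomial. This forces a whole one-parameter family of such forms, in characteristic zero, to be limits of logarithmic forms with \emph{one and the same} family of polar curves.

The second step is geometric (Section~\ref{sec:reciprocity}). We show that every family of this kind satisfies a \emph{reciprocity condition}
$$\lambda_1\wedge\eta_1+\dots+\lambda_n\wedge\eta_n=0,$$
where $\eta$ is a suitable form of the first kind on the spectral surface. This identity between $2$-forms is vacuous in one variable. For $M_s$ its left-hand side is $dx\wedge dt/(2t(1-t^2))$.

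We end with two consequences, for generic heat systems and for analytic unfoldings near a line.

\section{Preliminaries}

\subsection{Regular and confluent systems}
A \emph{system} of size $n$ in $d$ variables is an equation \eqref{system} in which the $A_i$ are $n\times n$ matrices of algebraic functions. Its \emph{graph} is the closure in projective space of the graph of $x\mapsto(A_1,\dots,A_d)$, and its \emph{degree} is the degree of this variety. The system defines a connection on a dense open subset of its graph.

The system is \emph{regular} if the restriction of this connection to every algebraic curve has only regular singular points, including at infinity. By Deligne \cite[II.4--5]{De1}, it is equivalent to ask for a logarithmic extension to a compactification with normal crossings. It is also equivalent to ask for regularity at the generic points of the boundary divisor of a normal compactification. Regularity is preserved by algebraic gauge transformations, pull-backs, direct sums and tensor products.

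\begin{definition}
A system is \emph{confluent} if, on some nonempty open subset of $\C^d$, a branch of $\Omega$ is a uniform limit of branches of regular systems of the same size and of bounded degree.
\end{definition}

\begin{definition}
An \emph{unfolding} of $\Omega$ consists of
\begin{itemize}
\item a smooth connected algebraic curve $\Delta$, with a point $0$ and a local parameter $\eps$;
\item an affine variety $\cX$, \'etale over $\C^d\times\Delta$, whose fibres $X_\eps$ over $\Delta$ are nonempty and irreducible;
\item systems $\Omega_\eps$ on the $X_\eps$, with coefficients in $\mathcal O(\cX)$, which are regular for $\eps\ne0$ and such that $\Omega_0$ is the pull-back of $\Omega$.
\end{itemize}
\end{definition}

We freely replace $\Delta$ by a neighbourhood of a point above $0$ in a finite cover, and $\cX$ by an open subset meeting $X_0$.

\begin{lemma}\label{lem:algebraic}
A system is confluent if and only if it has an unfolding. In an algebraic family of systems with rational coefficients, the confluent members form a countable union of Zariski closed subsets.
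\end{lemma}
\begin{proof}
An unfolding clearly gives the required sequence. For the converse, let $\mathcal R_\delta$ be the set of graphs of regular systems in the Chow variety of cycles of dimension $d$ and degree $\delta$.

This set is constructible. Indeed, being the graph of a system is a constructible condition. Consider the system at the geometric generic point of an irreducible family. If it is regular, a logarithmic extension spreads out over a dense open subset of the family. If it is not, it is irregular at some point of some curve. By the cyclic vector lemma and Fuchs' criterion, this also spreads out. Noetherian induction proves the claim.

If $\Omega$ is confluent, a subsequence of the approximating graphs converges in one Chow variety. So the graph $\Gamma$ of $\Omega$ is a component of a cycle in the Zariski closure $\overline{\mathcal R}_\delta$. Suppose only this last property. Choose a curve $\Delta\to\overline{\mathcal R}_\delta$ sending $0$ to that cycle and $\Delta\setminus0$ into $\mathcal R_\delta$. Normalize the total space of the family of cycles, and choose a divisor above $\Gamma$. After a ramified base change, the map to $\C^d\times\Delta$ is \'etale at its generic point, by Abhyankar's lemma. A small affine neighbourhood of this point is an unfolding.

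Finally, being contained in some cycle of $\overline{\mathcal R}_\delta$ is a closed condition on $\Gamma$, because $\overline{\mathcal R}_\delta$ is projective. This gives the second assertion.
\end{proof}

In particular, a confluent system is a limit of regular ones near every point outside a hypersurface. Hence confluence is preserved by direct sums and tensor products, as well as by algebraic gauge transformations.

\subsection{Heat systems}
Let $U$ and $B$ be constant $n\times n$ matrices, and put $g=(U-t)^{-1}$ and $A=g\,(x+B)$. The \emph{heat system} $M(U,B)$ is
\begin{equation}\label{heat}
\partial_xy=A\,y,\qquad \partial_ty=\tfrac12(g+A^2)\,y.
\end{equation}
It is integrable, because $\partial_xA=g$ and $\partial_tA=gA$. With $\partial=\partial_x$ and $\hat x=x+t\partial$, it can be written
$$(U\partial-\hat x)\,y=B\,y,\qquad \partial_ty=\tfrac12\partial^2y.$$
Such presentations of modules over the Weyl algebra, and the action of symplectic shears on them, are studied by Boalch \cite{Bo}; the generic case of size three is attached to the fourth Painlev\'e equation. The image of $M(U,B)$ under $x\mapsto-x$ is its \emph{mirror} $M(U,-B)$. The system $M_s$ of \eqref{Ms} is a heat system with $U=\operatorname{diag}(1,-1,0)$.

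\subsection{Some conventions}\label{conventions}

\emph{Spectral polynomials.} In two variables $x,t$, a spectral polynomial is a product
$$\chi=\prod_{i=1}^n(z-\lambda_i),$$
where the $\lambda_i$ are algebraic $1$-forms. We regard it as a polynomial in the commuting variables $z,dx,dt$. Its \emph{spectral surface} $\Lambda$ is the union of the Zariski closures of the graphs of the $\lambda_i$ in $T^*\C^2$. We replace $\Lambda$ by smooth dense open subsets as needed. It carries the tautological form $\lambda$. For a $1$-form $\eta$ on $\Lambda$, let $\eta_i$ be its pull-back by the section $\lambda_i$, and put
$$\langle\chi,\eta\rangle=\sum_{i=1}^n\lambda_i\wedge\eta_i.$$
This is additive for products of spectral polynomials. A form is \emph{of the first kind} if it is holomorphic on a smooth completion.

\emph{Local systems.} Cohomology has complex coefficients. A local system is \emph{bounded} if its monodromy group is relatively compact. If an irreducible local system is unbounded, so are all the irreducible constituents of its pull-back to a finite cover.

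\emph{Hodge theory.} We use the following facts.
\begin{enumerate}
\item[(H1)] Let $Z$ be a normal crossing divisor in a smooth projective variety $Y$. Logarithmic $q$-forms are closed and are identified with $F^qH^q(Y\setminus Z)$. One has $H^1(Y\setminus Z)=F^1+H^1(Y)$. Residues embed $H^1(Y\setminus Z)/H^1(Y)$ in the vector space spanned by the components of $Z$. Morphisms of real mixed Hodge structures are strict for $F$. See \cite{De2}.
\item[(H2)] For a smooth projective family over an algebraic curve, the local system $H^1$ is semisimple. The Hodge components of a flat map between two such local systems are flat \cite{De2,Sch}. Hence the central idempotents of the algebra of flat endomorphisms have type $(0,0)$, since they are fixed by any connected group of automorphisms.
\item[(H3)] Let $f:\overline\cY\to\mathbb D$ be a projective semistable degeneration with special fibre $\overline Y_0$. Then $H^1$ of a nearby fibre carries a limit mixed Hodge structure. Its $F^1$ is the fibre at $0$ of the vector bundle $f_*\Omega^1_{\overline\cY/\mathbb D}(\log\overline Y_0)$, and its $W_1$ is $H^1(\overline Y_0)$ as a mixed Hodge structure. Flat real endomorphisms of type $(0,0)$ act on this structure and on this bundle \cite{Sch,St,Cl}.
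\end{enumerate}

\section{The realization of unfoldings}\label{sec:positive}

\subsection{One variable, and size at most two}

\begin{proposition}\label{prop:small}
A system is confluent if it is pulled back from a curve, or if its size is at most two.
\end{proposition}
\begin{proof}
Let $\Omega$ be a matrix of rational forms on a projective curve. Choose a nonconstant function $f$ whose polar divisor dominates that of $\Omega$. For general $\eps$, the form $\Omega/(1+\eps f)$ has only simple poles. Pulling back this family proves the first assertion.

Next let $\omega$ be a closed rational $1$-form on a smooth projective variety $X$, with poles along a normal crossing divisor. By (H1), there is a logarithmic form $\omega_0$ such that the class of $\omega-\omega_0$ comes from the Albanese variety of $X$. Choose a smooth curve $C$ mapping to the Albanese variety, such that the sum map from some $C^m$ is surjective. On a generically finite cover of $X$, the Albanese map is a sum of maps $f_j$ to $C$. On this cover
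$$\omega=\omega_0+\sum_jf_j^*\nu+df,$$
with $\nu$ a rational form on $C$ and $f$ a rational function. By the first paragraph, $\omega$ is a limit of logarithmic forms of bounded degree. So the system $\omega J$ is confluent for every constant matrix $J$. This settles size one.

In size two we may twist by a system of size one and assume $\tr\Omega=0$. We then apply a theorem of Loray, Pereira and Touzet \cite[Theorem E]{LPT}. It says that an irregular flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold is of one of two kinds, up to a generically finite pull-back, a birational gauge transformation and a twist of rank one. Either it is pulled back from a curve, or it is $\omega J$ with $\omega$ closed and $J$ a constant diagonal or nilpotent matrix. Both are confluent.
\end{proof}

\subsection{A heat system together with its mirror}
The next construction is a two-variable version of the passage from Okubo systems to Birkhoff systems \cite{Sc,Kl}.

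\begin{proposition}\label{prop:double}
For all $U$ and $B$, the system $M(U,B)\oplus M(U,-B)$ is confluent.
\end{proposition}
\begin{proof}
Let $y$ and $\check y$ be the unknowns of the two summands. Put
$$Y=\begin{pmatrix}y+\check y\\(U-t)(y-\check y)/x\end{pmatrix},\qquad
T=\begin{pmatrix}U&-B\\0&U\end{pmatrix},\qquad
K=\frac12\begin{pmatrix}0&0\\B&-1\end{pmatrix},$$
and $G_a=(T-a)^{-1}$. Then $K^2=-K/2$ and $G_t=\left(\begin{smallmatrix}g&gBg\\0&g\end{smallmatrix}\right)$. Substitution in \eqref{heat} gives
\begin{equation}\label{double}
\partial_xY=\Bigl(xG_t+\frac{2K}x\Bigr)Y,\qquad
\partial_tY=\Bigl(\frac{x^2}2G_t^2+\frac12G_t+G_tK+KG_t\Bigr)Y.
\end{equation}

For $\mu\in\C$ put $\alpha=\mu+\frac12+K$ and $\beta=\mu-K$. Then $\alpha\beta=\beta\alpha$ is the scalar $c=\mu(\mu+\frac12)$. In new variables $a,b$, consider the closed form
\begin{equation}\label{regular}
G_a\alpha\,da-\beta G_b\,db+K\,\frac{da-db}{a-b}.
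\end{equation}
Since $(a-b)G_aG_b=G_a-G_b$, the commutator of its two coefficients is $-1/(a-b)$ times
$$\bigl(cG_a-\beta G_a\alpha+[G_a,K]\alpha\bigr)-\bigl(cG_b-\beta G_b\alpha-\beta[K,G_b]\bigr).$$
Both brackets vanish. So \eqref{regular} is integrable for every matrix $T$. When $T$ is diagonalizable, it is a combination of logarithmic differentials with constant coefficients, hence regular.

Substitute $a=t+\eps x^2/2$, $b=t$ and $\mu=1/\eps$. The coefficients of $dx$ and $dt$ become
$$\eps xG_a\alpha+\frac{2K}x,\qquad \frac{x^2}2G_aG_t+G_a\bigl(\tfrac12+K\bigr)+KG_t.$$
They tend to those of \eqref{double} as $\eps\to0$. At the same time, we approximate $T$ by diagonalizable matrices.
\end{proof}

\section{The reduction modulo $p$}\label{sec:modp}

\subsection{Limits of logarithmic spectral polynomials}\label{limits}
Fix an unfolding of a system of size $n$ in the variables $x,t$, and let $\K=\C(\Delta)$. After a base change, the generic fibre of $\cX$ has a smooth projective completion $S$ over $\K$, with normal crossing boundary $D$, to which the connection extends logarithmically. These data give a family $(S_\eps,D_\eps)$ over $\Delta\setminus0$.

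Consider the finite-dimensional $\K$-vector space
$$\mathcal A=\bigoplus_{j=1}^nz^{n-j}H^0\bigl(S,\operatorname{Sym}^j\Omega^1_S(\log D)\bigr).$$
Its elements are polynomials in $z,dx,dt$ with coefficients in $\C(\cX)$. Those without a pole along $X_0$ form a lattice over the local ring of $\Delta$ at $0$: to bound denominators, evaluate along finitely many sections on which $x$ and $t$ are constant. Choose a basis $e_1,\dots,e_r$ of this lattice. The restrictions $\bar e_i$ to $X_0$ are linearly independent over $\C$. After shrinking, the $e_i$ are regular on $\cX$.

Put $\chi_h=z^n+\sum h_ie_i$. The condition that $\chi_h$ split into linear factors over an algebraic closure is closed. It is given by universal equations with integer coefficients, and these give polynomial equations in $h$ over $\K$. Let $\cZ\subset\Delta\times\C^r$ be the closure of the variety which they define over $\K$, and let $\cZ_0$ be its fibre at $0$. We identify $h\in\cZ_0$ with $z^n+\sum h_i\bar e_i$, and call it a \emph{limit spectral polynomial} of the unfolding.

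\subsection{The $p$-curvature of a confluent system}
Let $R\subset\C$ be a finitely generated ring, smooth over $\Z$, over which all these data are defined. For a large prime $p$, let $\kappa$ be the fraction field of a component of $R/pR$.

We view a system as the differential module having the unknowns $y_1,\dots,y_n$ as a basis. After reduction to $\kappa$, the operators $\psi_x=\partial_x^p$ and $\psi_t=\partial_t^p$ on this module are linear. They commute with each other and with the derivations. More generally, the $p$-curvature $\psi(v)=\nabla_v^p-\nabla_{v^p}$ is $p$-linear in the vector field $v$ \cite[\S5]{Ka}. Let $\chi^{[p]}$ be obtained by taking the $p$-th roots of the coefficients of
\begin{equation}\label{charpoly}
\det(z-\psi_x\,dx-\psi_t\,dt).
\end{equation}
The descent argument in the next proof is that of Laszlo and Pauly \cite{LP}.

\begin{proposition}\label{prop:pcurv}
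For all large $p$, the polynomial $\chi^{[p]}$ of the system $\Omega_0$ is a point of the reduction of $\cZ_0$, with coordinates in $\kappa^{1/p}$.
\end{proposition}
\begin{proof}
Let $\K_\kappa$ be the function field of the reduction of $\Delta$. We first form $\chi^{[p]}$ for the generic fibre, over $\K_\kappa$. The coefficients of \eqref{charpoly} are killed by $\partial_x$ and $\partial_t$. So their $p$-th roots lie in the function field of $S$ over $\K_\kappa^{1/p}$.

By $p$-linearity, $\chi^{[p]}$ can be computed in any local frame of vector fields. Use logarithmic vector fields, which are stable under $p$-th powers, and the logarithmic extension of the connection. The coefficients of \eqref{charpoly} are then regular. By normality, so are their $p$-th roots. For large $p$, the formation of $\mathcal A$ commutes with reduction. Thus $\chi^{[p]}=\chi_h$, with $h_i\in\K_\kappa^{1/p}$.

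The matrices $\psi_x,\psi_t$ commute, so $\chi_h$ splits. Each generator of the ideal of $\cZ$ has a power in the ideal over $\K$ of the splitting equations. These finitely many identities survive reduction for large $p$. Hence $h$ satisfies the equations of $\cZ$.

Finally, $\Omega_\eps$ has no pole along $X_0$. So $\chi^{[p]}$ has none, and it restricts there to the corresponding polynomial of $\Omega_0$. The $\bar e_i$ remain linearly independent for large $p$. Therefore the $h_i$ have no pole at $\eps=0$, and we can specialize them.
\end{proof}

\subsection{The $p$-curvature of $M_s$}
Put
$$F(\xi,\zeta)=(\zeta+1)(\xi^2-\zeta^2),\qquad Q(\xi)=F(\xi,x+t\xi)-\sigma.$$
The cubic $Q$ has leading coefficient $t(1-t^2)$. With $\xi_1,\xi_2,\xi_3$ its roots, define
\begin{equation}\label{chisigma}
\chi_\sigma=\prod_{i=1}^3\bigl(z-\xi_i\,dx-\tfrac12\xi_i^2\,dt\bigr).
\end{equation}
The coefficients of $\chi_\sigma$ are polynomials in $\sigma$. Let $\check\chi_\sigma$ be its image under $x\mapsto-x$.

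\begin{proposition}\label{prop:compute}
Let $p=6m+1$ be prime. There is a polynomial $f_p\in\F_p[s]$, with $f_p'\neq0$, such that for $s$ transcendental over $\F_p$ the system $M_s$ has
$$\chi^{[p]}=\chi_\sigma,\qquad \sigma^p=f_p(s).$$
\end{proposition}
\begin{proof}
The equations \eqref{Ms} read $(\partial-\hat x)y_1=y_2$, $-(\partial+\hat x)y_2=y_3$ and $-(\hat x+1)y_3=sy_1$. So
$$Ly_1=sy_1,\qquad L=(\hat x+1)(\partial+\hat x)(\partial-\hat x),\qquad[\partial,\hat x]=1.$$
As in \cite[\S3.2]{Ko}, represent the Weyl algebra by $p\times p$ matrices over $\F_p[\alpha,\beta]$, with
$$\partial=\alpha+v,\qquad\hat x=\beta+u,$$
where $v=d/du$ acts on $\F_p[u]/(u^p)$. This representation is faithful. Indeed, the monomials $\hat x^i\partial^j$ with $0\le i,j<p$ form a basis of the Weyl algebra over its centre, and their images form a basis of the matrix algebra. Each factor of $L$ is a scalar plus a nilpotent matrix, so $\det L=F(\alpha^p,\beta^p)$.

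The trace of $u^iv^j$ vanishes for $i\ne j$. For $i=j\le p-1$, it is the sum over $\F_p$ of a monic polynomial of degree $i$. This is $0$ for $i<p-1$, and $-1$ for $i=p-1$. Thus operators of degree less than $2p-2$ in $u,v$ have trace zero. It follows that $\tr L^k$ has degree at most $3k-2p+2$ in $\alpha,\beta$, which is less than $p$ when $k<p$.

The derivatives of $L$ with respect to $\alpha$ and $\beta$ are $[L,u]$ and $[v,L]$. So $\tr L^k$ is a polynomial in $\alpha^p,\beta^p$, and it is constant for $k<p$. It vanishes for $k<4m$. For $k=4m$, it is minus the coefficient of $u^{6m}v^{6m}$ in the commutative polynomial $u^{4m}(v^2-u^2)^{4m}$. This is $\pm\binom{4m}m$, which is nonzero in $\F_p$. Newton's identities now give
$$\det(s-L)=f_p(s)-F(\alpha^p,\beta^p),\qquad f_p(s)=s^p+c\,s^{2m+1}+\text{lower terms},$$
with $c\ne0$. In particular $f_p'\ne0$.

By the Cayley--Hamilton theorem, $f_p(L)=F(\partial^p,\hat x^p)$ in the Weyl algebra. On our module, $\hat x^p=x^p+t^p\psi_x$. Therefore
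\begin{equation}\label{cubic}
F(\psi_x,x^p+t^p\psi_x)-f_p(s)
\end{equation}
kills $y_1$. This operator is linear and commutes with $\partial$, so it also kills $y_2$ and $y_3$. As a cubic in $\psi_x$, it is irreducible over $\kappa(x^p,t^p)$: the surface which it defines is the product of a line with the smooth cubic curve $F=f_p(s)$. So it is proportional to the characteristic polynomial of $\psi_x$.

Finally, $\partial_ty_i=\frac12\partial^2y_i$ implies $\partial_t^py_i=\frac12\partial^{2p}y_i$. Hence $\psi_t=\frac12\psi_x^2$, and taking $p$-th roots gives \eqref{chisigma}.
\end{proof}

The proof also shows that $M_s$ is irreducible over $\C(x,t)$ for transcendental $s$. Indeed, a proper subsystem would reduce modulo $p$ and factor the cubic \eqref{cubic}.

\subsection{Returning to characteristic zero}

\begin{proposition}\label{prop:family}
Let $s\in\C$ be transcendental. Suppose given
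\begin{itemize}
\item an unfolding of a system $N$, with limit spectral polynomials $\cZ_0'$;
\item an unfolding of $M_s^{\oplus a}\oplus\check M_s^{\oplus b}\oplus N$, with limit spectral polynomials $\cZ_0$.
\end{itemize}
Then the algebraic set
$$\mathcal T=\bigl\{(\sigma,\chi')\in\C\times\cZ_0'\ :\ \chi_\sigma^a\,\check\chi_\sigma^{\,b}\,\chi'\in\cZ_0\bigr\}$$
contains an irreducible curve on which $\sigma$ is nonconstant. For $N=0$, we take $\cZ_0'=\{1\}$.
\end{proposition}
\begin{proof}
The polynomials are compared in a common function field, in which the two copies of $N$ agree. Suppose that $\sigma$ takes only finitely many values on $\mathcal T$. Then there is a nonzero polynomial $q(\sigma)$ with simple roots, a power of which lies in the ideal of the equations of $\mathcal T$.

Choose $R$ containing $s$ and the coefficients of all these data and identities. Since $s$ is transcendental, after localizing $R$ it has a derivation $\delta$ with $\delta s=1$. This induces a derivation of $\kappa$, so $s$ is transcendental over $\F_p$ in $\kappa$.

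Take a large prime $p\equiv1\pmod6$. The polynomial $\chi^{[p]}$ is multiplicative for direct sums. By Propositions~\ref{prop:pcurv} and~\ref{prop:compute}, the reduction of $\mathcal T$ has a point with $\sigma^p=f_p(s)$. Then $q(\sigma)=0$, and $q$ is still separable. So $\sigma$ is both separable and purely inseparable over $\kappa$, and therefore lies in $\kappa$. This gives $f_p'(s)=\delta(\sigma^p)=0$, a contradiction.
\end{proof}

\section{The reciprocity condition}\label{sec:reciprocity}

Consider an algebraic family $\chi_c$ of spectral polynomials over a curve $C$. After shrinking $C$ and the surfaces $\Lambda_c$, the groups $H^1(\Lambda_c)$ form a local system.

\begin{theorem}\label{thm:reciprocity}
Suppose given
\begin{itemize}
\item an unfolding of a system in two variables;
\item a morphism $c\mapsto\chi_c$ from a smooth connected algebraic curve $C$ to its set $\cZ_0$ of limit spectral polynomials.
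\end{itemize}
Then the tautological forms $\lambda_c$ are closed. Let $\cV$ be the smallest local subsystem of $H^1(\Lambda_c)$ containing all their classes, and let $\cV'\subset\cV$ be an irreducible unbounded local subsystem. Then, for all but finitely many $c$, every form $\eta$ of the first kind on $\Lambda_c$ with class in $\cV'_c$ satisfies
$$\langle\chi_c,\eta\rangle=0.$$
\end{theorem}

The proof occupies this section. We prove the identity for $\eps\neq0$, and then show that $\eta$ is a limit of forms to which it applies.

\subsection{The spectral surfaces near the limit}
Every component of $\cZ$ dominates $\Delta$. So the image of $C$ lies in an irreducible surface in $\Delta\times\C^r$ or, if that image is a point, in a curve, which is contained in $\cZ$ and dominates $\Delta$. In the second case take the product of this curve with $C$. After normalization, finite covers and shrinking, we obtain
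\begin{itemize}
\item a smooth surface $\cB$, with a smooth morphism to $\Delta$ whose fibres $\cB_\eps$ are connected;
\item a morphism $\cB\to\cZ$ over $\Delta$, whose restriction to $\cB_0$ factors through a dominant map $\cB_0\to C$.
\end{itemize}
We replace $C$ by $\cB_0$. This does not change $\cV$. The system $\cV'$ may become reducible, but all its constituents remain unbounded.

Factor the resulting spectral polynomial over the function field of $\cB\times_\Delta\cX$. For each irreducible factor, repeated according to its multiplicity, take the normalization in the field generated by a root. The disjoint union is a finite cover of degree $n$. It carries a relative $1$-form $\lambda$ whose $n$ branches are the roots.

After a base change of $\Delta$, this cover is unramified at the generic point of $\cB_0\times X_0$. Restricting to a suitable open subset, and shrinking $\cB$, we get a finite \'etale cover $\cY^\circ$ of an open subset of $\cB\times_\Delta\cX$. It has nonempty smooth fibres $Y_b^\circ$ over $\cB$, and $\lambda$ is regular on it.

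For $b\in\cB_\eps$ with $\eps\ne0$, complete $Y_b^\circ$ to a smooth projective surface $Y_b$, possibly disconnected. We arrange that there is a morphism $\pi:Y_b\to S_\eps$, and that $Z_b=\pi^{-1}(D_\eps)$ has normal crossings. After removing from $\cB$ finitely many curves other than $\cB_0$, this can be done in a smooth family over $\cB\setminus\cB_0$.

In a local frame of $\Omega^1_{S_\eps}(\log D_\eps)$, the components of $\lambda$ are roots of monic polynomials with holomorphic coefficients. So $\lambda$ is logarithmic on $(Y_b,Z_b)$, hence closed. By continuity, it is closed on the fibres over $\cB_0$ as well.

For $c\in\cB_0$, the surface $Y_c^\circ$ maps generically finitely onto the components of $\Lambda_c$, compatibly with $\lambda$. Pull-back is injective on $H^1$. We can therefore regard $\cV'\subset\cV$ as local subsystems of $H^1(Y_c^\circ)$, and $\eta$ as a form on $Y_c^\circ$.

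\subsection{The identity for $\eps\ne0$}
On the curve $\cB_\eps$ we have the local systems
$$\cH_b=H^1(Y_b\setminus Z_b)\ \supset\ \cP_b=H^1(Y_b).$$
By (H1), $\cH/\cP$ has finite monodromy. By (H2), we can write $\cP=\cP'\oplus\cP''$, where $\cP'$ is the sum of the unbounded irreducible subsystems and $\cP''$ is the sum of the bounded ones. The projector onto $\cP'$ is real and has type $(0,0)$. Over a small punctured disk in $\Delta$, the map $\cB\to\Delta$ is topologically locally trivial. So this projector is flat in the $\eps$ direction too.

\begin{lemma}\label{lem:vanishing}
Let $\theta$ be a holomorphic $1$-form on $Y_b$ with class in $\cP'$. Then $\pi_*(\lambda\wedge\theta)=0$, where $\pi_*$ is the sum over the sheets.
\end{lemma}
\begin{proof}
The pair $(S,D)=(S_\eps,D_\eps)$ is constant along $\cB_\eps$. In $H^2(S\setminus D)$, the subspace $F^2$ meets the image of $H^{1,1}(S)\oplus H^{0,2}(S)$ only in $0$. Choose a linear projection $\rho$ onto $F^2$ which kills this image. Then
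$$\phi(u,v)=\rho\,\pi_*(u\cup v)$$
is a flat pairing on $\cH$, with values in a fixed vector space.

If $u\in\cP$ and $v\in\cP^{0,1}$, then $\pi_*(u\cup v)$ comes from $H^{1,1}(S)\oplus H^{0,2}(S)$, so $\phi(u,v)=0$. Hence the local subsystem
$$\mathcal N=\{v\in\cP':\phi(\cP,v)=0\}$$
contains $(\cP')^{0,1}$. Its orthogonal in $\cP'$, for the symplectic form of a polarization, is a local subsystem contained in $(\cP')^{0,1}$. The invariant Hermitian form is definite on this orthogonal, which is therefore bounded, and so zero. Thus $\mathcal N=\cP'$.

It follows that $\phi$ induces a flat pairing between $\cH/\cP$ and $\cP'$. The first has finite monodromy, and the second has no bounded constituent. So this pairing vanishes.

The trace of a logarithmic $2$-form is logarithmic. By (H1), $\pi_*(\lambda\wedge\theta)$ is identified with its class in $F^2$, which is $\phi(\lambda,\theta)=0$.
\end{proof}

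\subsection{Passing to the limit}
Since $\cY^\circ\to\cB$ is a submersion, compact cycles in $Y_c^\circ$, for $c\in\cB_0$, can be moved into nearby fibres. So can homologies between them. Dually, for $b\notin\cB_0$ close to $c$, we get a map
$$\operatorname{sp}:\cH_b\longrightarrow H^1(Y_c^\circ).$$
Choose a compact subsurface $K\subset\cB_0$ onto which $\cB_0$ retracts, with $c$ in its interior. Near $K$, the surface $\cB$ is the product of $K$ with a disk $\mathbb D$. Over $K\times(\mathbb D\setminus0)$, the map $\operatorname{sp}$ is a morphism of local systems, whose target is pulled back from $K$.

\begin{lemma}\label{lem:image}
One has $\cV'\subset\operatorname{sp}(\cP')$.
\end{lemma}
\begin{proof}
The image of $\operatorname{sp}$ is a local subsystem on $K$, independent of $\eps$. The periods of $\lambda_b$ tend to those of $\lambda_c$. So this image contains all the classes $[\lambda_c]$, and hence contains $\cV$. The constituents of $\operatorname{sp}(\cH)/\operatorname{sp}(\cP')$ are bounded, because those of $\cH/\cP'$ are. Therefore $\cV'$ maps to zero in this quotient.
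\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:reciprocity}]
Restrict the family $Y_b$ to an algebraic curve through $c$ transverse to $\cB_0$. After a base change, take a semistable model $\overline\cY\to\mathbb D$. We can assume that it contains the restriction of $\cY^\circ$, apart from a nowhere dense closed subset of $Y_c^\circ$, which we remove.

Give $\cP$ its limit mixed Hodge structure (H3). The map $\operatorname{sp}:\cP\to H^1(Y_c^\circ)$ is a morphism of mixed Hodge structures. Indeed, it is defined over $\mathbb Q$. On $W_1=H^1(\overline Y_0)$ it is the restriction map, so it respects weights. On $F^1$ it is the restriction of relative logarithmic forms, and these give logarithmic forms on the components of $\overline Y_0$.

The summand $\cP'$ is a real mixed Hodge substructure. By Lemma~\ref{lem:image} and strictness,
$$[\eta]\in F^1\cap\operatorname{sp}(\cP')=\operatorname{sp}(F^1\cP').$$
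So there is a holomorphic section $\theta_\eps$ of $\Omega^1_{\overline\cY/\mathbb D}(\log\overline Y_0)$, with class in $\cP'$ for $\eps\ne0$, such that $\theta_0$ is cohomologous to $\eta$ on $Y_c^\circ$. Both forms are logarithmic, so they are equal by (H1).

By Lemma~\ref{lem:vanishing}, the sum of $\lambda\wedge\theta_\eps$ over the $n$ sheets vanishes for $\eps\ne0$. Near a general point of $X_0$, these sheets and these forms depend holomorphically on $\eps$, up to $\eps=0$. In the limit, $\langle\chi_c,\eta\rangle=0$.
\end{proof}

\section{The confluence theorem}

\subsection{The spectral surface of $M_s$}
Let $E_\sigma$ be the projective cubic $F(\xi,\zeta)=\sigma$. It is smooth for general $\sigma$, and it is a triangle of lines for $\sigma=0$. So its $j$-invariant is nonconstant. The local system $\cE=H^1(E_\sigma)$ has monodromy of finite index in $SL_2(\Z)$. It is irreducible and unbounded on every finite cover of the base. Let $\omega=d\zeta/F_\xi$ be the holomorphic form on $E_\sigma$.

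The substitution $\zeta=x+t\xi$ identifies the spectral surface $\Lambda_\sigma$ of $\chi_\sigma$ with a dense open subset of $E_\sigma\times\C$.

\begin{lemma}\label{lem:trace}
The classes of the tautological forms on the $\Lambda_\sigma$ generate $\cE$. If $\check\omega$ denotes the image of $\omega$ on the mirror surface, then
$$\langle\chi_\sigma,\omega\rangle=-\langle\check\chi_\sigma,\check\omega\rangle=\frac{dx\wedge dt}{2t(1-t^2)}.$$
\end{lemma}
\begin{proof}
We have
$$\lambda=\xi\,dx+\tfrac12\xi^2dt=\xi\,d\zeta-d\bigl(\tfrac12t\xi^2\bigr).$$
The form $\xi\,d\zeta$ has no residues. It is holomorphic above $\zeta=-1$, and $\xi=\pm\zeta+O(\zeta^{-2})$ above $\zeta=\infty$. So its class lies in $\cE$. The derivative of this class with respect to $\sigma$ is $[\omega]\ne0$, which proves the first assertion.

Next,
$$dx+\xi\,dt=d\zeta-t\,d\xi=(F_\xi+tF_\zeta)\,\omega=Q'(\xi)\,\omega.$$
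Therefore
$$\langle\chi_\sigma,\omega\rangle=\frac12\sum_{i=1}^3\frac{\xi_i^2}{Q'(\xi_i)}\,dx\wedge dt.$$
By Lagrange interpolation, the sum is the inverse of the leading coefficient of $Q$. The substitution $x\mapsto-x$ changes the sign of the result.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{thm:main}
Suppose given
\begin{itemize}
\item a transcendental number $s$ and integers $a,b\ge0$;
\item a confluent system $N$ in the variables $x,t$, possibly zero.
\end{itemize}
Then $M_s^{\oplus a}\oplus\check M_s^{\oplus b}\oplus N$ is confluent if and only if $a=b$. In particular, the irreducible system $M_s$ is not confluent.
\end{theorem}
\begin{proof}
If $a=b$, apply Proposition~\ref{prop:double}. Conversely, suppose that the sum is confluent and, by symmetry, that $a>b$. Lemma~\ref{lem:algebraic} and Proposition~\ref{prop:family} give a smooth curve $C$, a nonconstant function $\sigma$ on $C$, and families
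$$\chi'_c\in\cZ_0',\qquad \chi_c=\chi_\sigma^a\,\check\chi_\sigma^{\,b}\,\chi_c'\in\cZ_0.$$
Let $\Lambda_c$ be the spectral surface of $\chi_c$, with smooth completion $\overline\Lambda_c$. Let $\cV$ be as in Theorem~\ref{thm:reciprocity}. By Lemma~\ref{lem:trace}, restriction to $\Lambda_\sigma$ maps $\cV$ onto $\cE$. If $b>0$, restriction to the mirror surface gives the same map to $\cE$, since the two tautological forms correspond.

The subsystem $\cV\cap H^1(\overline\Lambda_c)$ is semisimple, and the quotient of $\cV$ by it has finite monodromy. So it contains a subsystem $\cV'$ mapping isomorphically onto $\cE$.

The resulting flat inclusion $\cE\to H^1(\overline\Lambda_c)$ has type $(0,0)$. Indeed, its components of types $(1,-1)$ and $(-1,1)$ are flat by (H2). Each of them kills a line of the irreducible system $\cE$, and so vanishes. Hence there is a form $\eta$ of the first kind, with class in $\cV'$, which restricts to $\omega$ on $\Lambda_\sigma$ and to $\check\omega$ on the mirror surface if $b>0$.

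Theorem~\ref{thm:reciprocity} gives $\langle\chi_c,\eta\rangle=0$ for general $c$. It also gives $\langle\chi_c',\eta\rangle=0$. Indeed, restriction to the spectral surface of $\chi'_c$ maps $\cV'$ into the local system generated by the tautological classes there. The image is either isomorphic to $\cE$, and the theorem applies, or zero, and $\eta$ vanishes on that surface. Subtracting and using Lemma~\ref{lem:trace}, we find
$$(a-b)\,\frac{dx\wedge dt}{2t(1-t^2)}=0,$$
a contradiction.
\end{proof}

\begin{theorem}\label{thm:range}
All integrable systems of size $n$ in $d$ variables with algebraic coefficients are confluent if and only if $d=1$ or $n\le2$.
\end{theorem}
\begin{proof}
Sufficiency is Proposition~\ref{prop:small}. For $d=2$ and $n\ge3$, add to $M_s$ the trivial system of size $n-3$ and apply Theorem~\ref{thm:main}. For $d>2$, regard this system as independent of the other variables. If it were confluent, we could restrict the approximating systems to a plane on which those variables are constant. The restrictions would be regular and of bounded degree, contradicting the case $d=2$.
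\end{proof}

\section{Ramifications}

The failure of confluence is the generic behaviour among heat systems.

\begin{corollary}
Let $n\ge3$. For $(U,B)$ outside a countable union of proper algebraic subsets, the heat system $M(U,B)$ of size $n$ is irreducible and is not confluent.
\end{corollary}
\begin{proof}
The system $M_s\oplus M(0,0)^{\oplus(n-3)}$ is a heat system. It is not confluent, by Proposition~\ref{prop:small} and Theorem~\ref{thm:main}. The second assertion now follows from Lemma~\ref{lem:algebraic}.

For irreducibility, take $U$ diagonal with distinct entries $u_i$, and fix a general $t$. The exponents of formal monodromy at $x=\infty$ are $\sum_{j\ne i}B_{ij}B_{ji}/(u_j-u_i)$. The solutions are entire in $x$, so the determinant of a subsystem has trivial monodromy. A nonzero proper subsystem would thus make a proper partial sum of these exponents an integer. This fails for very general $B$.
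\end{proof}

The obstruction also applies to analytic families defined only near a line.

\begin{corollary}
Let $s$ be transcendental, and let $V$ be a neighbourhood of a line in $\CP^2$. There is no family $\Omega_\eps$ of integrable systems, meromorphic on $V\times\mathbb D$, which restricts to $M_s$ at $\eps=0$ and has only regular singularities in $V$ for $\eps\ne0$.
\end{corollary}
\begin{proof}
We may take $V$ connected. By Levi's extension theorem, meromorphic functions on $V$ are rational. So each $\Omega_\eps$ is rational. Choose a line in $V$ which is not contained in the polar set at $\eps=0$. Its intersection number with the polar divisor is constant for small $\eps$, so the degrees are bounded. Every curve in $\CP^2$ meets $V$. By Deligne's criterion, $\Omega_\eps$ is therefore regular for $\eps\ne0$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
Three questions are not settled here. The transcendence of $s$ is used in Proposition~\ref{prop:family}, and the proof says nothing about algebraic $s$. The argument is global, and does not apply to transcendental unfoldings of a germ at a single point. Finally, Proposition~\ref{prop:double} shows that every heat system is a direct summand of a confluent system; we do not know whether this holds for all integrable systems.
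\end{remark}

\end{document}
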